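\documentclass[12pt]{amsproc}
\usepackage{amssymb}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Compact groups with many Engel pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Engel condition; probabilistic identities; finite groups; profinite groups}
\subjclass[2020]{20F45, 20P05, 20E18, 22C05}
\begin{abstract}
Let $G$ be a compact group in which the commutator $[x,y,\dots,y]$, with $y$ repeated $n$ times, takes some value with probability at least $\eps>0$. We show that $G$ has an open normal $m$-Engel subgroup of index at most $m$, where $m$ depends only on $n$ and $\eps$.
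\end{abstract}

\maketitle
\section{Introduction}

For elements $x,y$ of a group put $[x,{}_0\,y]=x$ and $[x,{}_{n+1}\,y]=[[x,{}_n\,y],y]$. A group is \emph{$n$-Engel} if it satisfies the identity $[x,{}_n\,y]=1$, and it is \emph{Engel} if each pair of its elements satisfies this equation for some $n$. Finite Engel groups are nilpotent. Engel groups are locally nilpotent when they are linear (Gruenberg \cite{grue}), profinite (Wilson and Zelmanov \cite{wz}), or compact Hausdorff (Medvedev \cite{med}).

One way to weaken the Engel condition is to allow finitely many exceptional values. An element $g$ is \emph{almost right Engel} if there is a finite set that contains, for each $x$, all the commutators $[g,{}_n\,x]$ with $n$ large. \emph{Almost left Engel} elements are defined likewise using $[x,{}_n\,g]$. Shumyatsky \cite{shu} proved that a linear group consisting of almost right Engel elements is finite-by-hypercentral. Compact groups consisting of almost left Engel elements are finite-by-(locally nilpotent) by a theorem of Khukhro and Shumyatsky \cite{ks}.

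For profinite groups it is much weaker still to ask that an Engel identity hold with positive probability. The case $n=1$ is covered by a theorem of P.~M.~Neumann \cite{neu}, which has analogues for longer simple commutators \cite{sha,es}. Less has been known about longer Engel words. A probability gap for $n=2$ was found in \cite{djmn}. Finitely generated linear groups \cite{ls1} and compact $p$-adic analytic groups \cite{kotvw} with a probabilistic identity are virtually soluble. Larsen and Shalev \cite{ls1} asked whether a finitely generated residually finite group with a probabilistic identity must satisfy an identity. This remained open for Engel words, even in pro-$p$ groups. In that direction de las Heras, Toti and Vannacci \cite{htv} asked whether all fibres of Engel words have measure zero in a profinite group involving all the groups $C_p\wr C_{p^k}$.

Our main result is as follows.

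\begin{theorem}\label{main} For every $n\geq1$ and $\eps>0$ there is an integer $m$ with the following property. Let $G$ be a compact group and $g\in G$. If the pairs $(x,y)$ with $[x,{}_n\,y]=g$ have Haar measure at least $\eps$, then $G$ has an open normal $m$-Engel subgroup of index at most $m$.
\end{theorem}

The essential case is that of finite groups, with no restriction on the number of generators. The theorem answers the question of \cite{htv} and settles the problem of Larsen and Shalev for all Engel words (see Corollary \ref{cor}). We do not solve that problem for arbitrary words.

Zelmanov's theorems on Lie algebras are not used in the proof of Theorem \ref{main}. Their place is taken by Proposition \ref{torsion}, on pro-$p$ groups with many elements of bounded order. The idea of working with a shortest identity in an associative envelope comes from Zelmanov's paper \cite{zel}, and our use of alternating sums follows the spirit of Razmyslov's work \cite{raz}. Pro-$p$ groups with an open coset of bounded exponent were recently studied by Lie methods in \cite{py}.

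\section{Engel pairs in finite groups}

From now on $n$ is fixed. We call $(x,y)$ an \emph{Engel pair} if $[x,{}_n\,y]=1$, and we write $\Pr(G)$ for the measure of the set of Engel pairs in $G$. Clearly $\Pr(G/N)\geq\Pr(G)$. The \emph{density} of a set in a coset is the normalized measure of their intersection. A quantity is \emph{bounded} if it has an upper bound in terms of $n$ and whichever of the parameters $\eps,K,C$ occur in the statement. The Fitting subgroup of $G$ is denoted by $F(G)$. We will use the fact that a symmetric subset of density $\delta$ containing $1$ in a finite group generates a subgroup in at most $3/\delta$ steps \cite[Lemma 2.1]{eb}.

Let $\mathcal F$ be the free group on $\xi_1,\xi_2$, and let $D_1,D_2\in\Z\mathcal F$ be the Fox derivatives of $[\xi_1,{}_n\,\xi_2]$. They are nonzero modulo every prime. If $V$ is an abelian normal subgroup of a group, written additively, then
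$$[xu,{}_n\,yv]=[x,{}_n\,y]\,(uD_1+vD_2)\qquad(u,v\in V),$$
where the $D_i$ are evaluated at $(x,y)$.

\begin{lemma}\label{axis} Let $V$ be a finite-dimensional vector space and $(x,y)$ an Engel pair in $GL(V)$. Put $r=\dim(VD_1+VD_2)$ and $r_k=\dim V(y-1)^k$.
\begin{enumerate}
\item If $r_{k-1}=r_k$, then $r_k\leq k^nr$. In particular, $y$ is unipotent if $r=0$.
\item For each $\eta>0$ there is $k=k(n,\eta)$ such that $r=0$ implies $r_k\leq\eta\dim V$.
\end{enumerate}
\end{lemma}
\begin{proof} Identify $V$ with the first summand of $V^3$ and define
$$(w,u,v)\tilde x=(wx+u,u,v),\qquad (w,u,v)\tilde y=(wy+v,u,v).$$
Put $c_i=[\tilde x,{}_i\,\tilde y]$ and $F_k=\ker(\tilde y-1)^k$. The image of $\tilde y-1$ is $V$, so $F_k$ has codimension $r_{k-1}$, while $\dim(V+F_k)/F_k=r_k$. Set $\rho_i(k)=\dim(F_kc_i+F_k)/F_k$. Since $c_n-1$ has rank $r$, we have $\rho_n(k)\leq r$. Since $(0,u,0)\in F_k$, the space $F_k\tilde x+F_k$ contains $V$, and so $\rho_0(k)\geq r_k$.

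Let $g=\tilde y^{c_i}$. As $c_{i+1}=g^{-1}\tilde y$, the map $F_k\to V^3/F_k$ induced by $g-1$ has rank $\rho_{i+1}(k)$. The image of $g-1$ is $V$, so the preimage of $F_k$ under $g-1$ has codimension $r_k$. Therefore this preimage has dimension $\rho_{i+1}(k)+r_{k-1}-r_k$ modulo $F_k$. By induction on $j$, the space $\ker(g-1)^j=F_jc_i$ has at most $j$ times that dimension modulo $F_k$. Hence, for $j\leq k$,
\begin{equation}\label{rho}
\rho_i(j)\leq j\,(\rho_{i+1}(k)+r_{k-1}-r_k)+(r_{j-1}-r_{k-1}).
\end{equation}
Taking $j=k$ we obtain (1).

If (2) fails, take a sequence of examples with $r=0$ in which the $k$th has $r_k>\eta\dim V$. Divide all the dimensions by $\dim V$ and pass to limits along a subsequence. Then \eqref{rho} still holds, $\rho_n(k)=0$, and the $r_k$ decrease to a positive limit. Letting first $k$ and then $j$ tend to infinity, we see that $\rho_{i+1}(k)\to0$ implies $\rho_i(j)\to0$. Thus $r_k\leq\rho_0(k)\to0$, a contradiction.
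\end{proof}

In the rest of this section $G$ is finite. Given a chief series through a normal subgroup $N$, let $\kappa_N(x,y)$ be the product of the orders $|MD_1+MD_2|$ over the abelian factors $M$ below $N$. Let $b(y)$ be the product, with multiplicities, of the characteristics of the abelian chief factors on which $y$ is not unipotent. By Lemma \ref{axis}, $b(y)\leq\kappa_G(x,y)$ for every Engel pair.

\begin{lemma}\label{cost} The sum of $\kappa_N(x,y)$ over the Engel pairs of $G$ is at most $\Pr(G/N)|G|^2$.
\end{lemma}
\begin{proof} Let $M\leq N$ be the lowest factor. An Engel pair of $G/M$ lifts to at most $|M|^2$ Engel pairs of $G$, and to at most $|M|^2/|MD_1+MD_2|$ if $M$ is abelian. Now use induction.
\end{proof}

The next lemma depends on the classification of finite simple groups. The count of independent coordinates is taken from Bors \cite{bors}.

\begin{lemma}\label{radical} If $\Pr(G)\geq\eps$, then the soluble radical of $G$ has bounded index.
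\end{lemma}
\begin{proof} By a theorem of Larsen and Shalev \cite{ls2}, a finite group satisfying a fixed nontrivial word with probability at least $\eps$ has nonabelian composition factors of bounded order. It is enough to bound their number, since the intersection of the centralizers of the nonabelian chief factors is soluble.

Let $\ell$ be the length of the Engel word and $N=S^k$ a nonabelian minimal normal subgroup, where $S$ is simple. We claim that Engel pairs have density at most $(1-|S|^{-\ell})^{k/\ell^2}$ in any $xN\times yN$. Applied along a chief series, this proves the lemma.

We may assume that $[x,{}_n\,y]\in N$. Each of the $k$ coordinates of $[xu,{}_n\,yv]$ depends on at most $\ell$ coordinates of $(u,v)\in N^2$, and each coordinate of $(u,v)$ affects at most $\ell$ of them. So at least $k/\ell^2$ of them depend on disjoint sets of variables. It remains to show that none is constant.

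The group $S$ has a nontrivial cyclic Sylow $r$-subgroup for some $r$ \cite[Theorem 4.9]{klst}. By the Frattini argument we may assume that $x$ and $y$ normalize a Sylow $r$-subgroup of $N$. Let $V\cong\F_r^k$ be its socle, on which $y$ acts monomially. By Burnside's transfer theorem, each simple factor contains an element multiplying the corresponding coordinate of $V$ by a scalar other than $1$. Adjusting $y$ by such elements, we arrange that $C_V(y)=1$. For $g$ normalizing $V$, the formula $[ug,y]=[u,y]^g[g,y]$ shows that commutation with $y$ maps $Vg$ onto $V[g,y]$. Hence the Engel word takes every value in $V[x,{}_n\,y]$.
\end{proof}

\begin{lemma}\label{top} Let $Q$ be a nilpotent normal subgroup of index at most $K$ in $G$, and let $b(y)\leq C$. Then $G$ has a normal subgroup $Q_1\leq Q$ of bounded index such that all elements of $yQ$ are unipotent on the chief factors below $Q_1$.
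\end{lemma}
\begin{proof} The chief factors below $Q$ are centralized by $Q$ and so have dimension at most $K$. The product of the orders of those on which $y$ is not unipotent is at most $C^K$. Let $s_p$ be the $p'$-part of $y$. By coprime action, $\prod_pC_{O_p(Q)}(s_p)$ has index at most $C^K$ in $Q$. Take $Q_1$ to be its normal core in $G$.
\end{proof}

\begin{lemma}\label{pair} Let $N$ be a soluble normal subgroup of $G$. Suppose that the elements which are unipotent on all chief factors below $N$ have density $\delta$ in $G$. Then $|N:F(N)|\leq1/\delta$.
\end{lemma}
\begin{proof} Let $y,y'$ be two such elements with $y^{-1}y'\in N$. It is enough to show that $y^{-1}y'$ centralizes each chief factor $M$ below $N$. Let $M$ have characteristic $p$, and use bars for images in $G/C_G(M)$. Then $\bar y,\bar y'$ are $p$-elements and $F=F(\bar N)$ is a $p'$-group. Both elements act trivially on the chief factors inside $F$, so they centralize $F$. Therefore $\bar y^{-1}\bar y'\in C_{\bar N}(F)\leq F$ is a $p'$-element commuting with $\bar y$. Since $\bar y'$ is a $p$-element, $\bar y=\bar y'$.
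\end{proof}

\begin{lemma}\label{single} Suppose that $\Pr(G)\geq\eps$, that $M$ is an abelian minimal normal subgroup, and that $F(G/M)$ has index at most $K$. Then $F(G)$ has bounded index.
\end{lemma}
\begin{proof} We need to bound the order of $\bar G=G/C_G(M)$. Let $M$ have characteristic $p$. The image $Q$ of $F(G/M)$ in $\bar G$ is a $p'$-group. Take a chief series through $M$, and let $Y$ be the image in $\bar G$ of the set of $y$ occurring in an Engel pair with $\kappa_G(x,y)\leq2/\eps$. By Lemma \ref{cost}, $Y$ has density at least $\eps/2$. Lemma \ref{top} gives a normal subgroup $Q_1\leq Q$ of bounded index and a coset $y_0Q_1$, in which $Y$ has density at least $\eps/2$, such that the $p$-part $s$ of $y_0$ centralizes $Q_1$.

Every $y\in y_0Q_1$ has $p$-part $s$, and $|s|\leq K$. So $M(y-1)^k=[M,s^{-1}y]$ for $k\geq K$. When $y\in Y$, this space has bounded order by Lemma \ref{axis}(1). Considering quotients of two such elements, we find a bounded $C$ for which the set $\{u\in Q:|[M,u]|\leq C\}$ has density bounded away from zero. It generates a normal subgroup $Q_2$ of bounded index, and $|[M,u]|$ is bounded for all $u\in Q_2$.

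If $Q_2=1$, we are done. Otherwise, over a splitting field, $M$ is a sum of nontrivial characters of $Z(Q_2)$. By averaging, some $u\in Z(Q_2)$ satisfies $|[M,u]|^2\geq|M|$. So $|M|$ is bounded, and hence so is $|\bar G|$.
\end{proof}

\begin{proposition}\label{fitting} If $\Pr(G)\geq\eps$, then $F(G)$ has bounded index.
\end{proposition}
\begin{proof} The statement is vacuous for $\eps>1$, so we may assume it for $3\eps/2$. Let $R$ be the soluble radical. Choose a normal subgroup $N\leq R$ of $G$ maximal subject to $\Pr(G/N)\leq\frac32\Pr(G)$. Then $F(G/N)$ has bounded index. Indeed, this follows from Lemma \ref{radical} if $N=R$, and from our assumption and Lemma \ref{single} otherwise.

By Lemma \ref{cost}, in at least half of the Engel pairs of $G$ the element $y$ is unipotent on all chief factors below $N$. By the same lemma, Engel pairs with $b(y)>4/\eps$ have density at most $\eps/4$. Thus the elements $y$ which are unipotent below $N$ and satisfy $b(y)\leq4/\eps$ have density at least $\eps/4$ in some coset of the preimage of $F(G/N)$. Apply Lemma \ref{top} to that coset in $G/N$. We obtain a soluble normal subgroup $N_1$ of bounded index in $G$ to which Lemma \ref{pair} applies with $1/\delta$ bounded. So $F(N_1)$ has bounded index in $G$.
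\end{proof}

\section{Elements of bounded order in pro-$p$ groups}

In profinite groups and rings, subgroups and ideals are taken to be closed and homomorphisms continuous. We use Nakayama's lemma for profinite modules without comment. If $G$ is finitely generated and virtually pro-$p$, the open ideals of $\F_p[[G]]$ are finitely generated on either side. Consequently each infinite quotient algebra, and each infinite finitely generated module, has a just infinite quotient. The following fact is a case of the martingale convergence theorem.

\begin{lemma}\label{density} Let $G$ be a countably based profinite group, $X\subseteq G^d$ a Borel set, and $N_1\geq N_2\geq\cdots$ normal subgroups with trivial intersection. For almost every $x\in X$, the density of $X$ in $x(N_i\times\dots\times N_i)$ tends to $1$.
\end{lemma}

The aim of this section is the next proposition.

\begin{proposition}\label{torsion} Let $S$ be an infinite finitely generated pro-$p$ group. Suppose that, for some power $q$ of $p$, the solutions of $y^q=1$ have positive measure. Then $S$ has a finite-dimensional representation with infinite image over $\Z_p$ or over $\F_p[[t]]$.
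\end{proposition}

Since periodic linear groups are locally finite, this contains Zelmanov's solution of the restricted Burnside problem for prime-power exponent.

Until the end of the section $S$ is a counterexample. We may take $S$ just infinite. It is not virtually nilpotent, for otherwise it would have an infinite image over $\Z_p$. Put $\Omega=\F_p[[S]]$. In any quotient algebra $A$ of $\Omega$, let $\m$ be the image of the augmentation ideal. For $N\trianglelefteq S$ let $J(N)$ be the ideal generated by $N-1$. It is open if $N\neq1$.

Say that $A$ has \emph{type $m$} if the set $Y=\{y\in S:(y-1)^m=0\text{ in }A\}$ has positive measure. This set is closed under conjugation, and $\Omega$ has type $q$. If $y\in Y$ and $Y$ has density greater than $1/2$ in $Ny$, then
\begin{equation}\label{deriv}
\sum_{a+b=m-1}(y-1)^a(z-1)y(y-1)^b\in J(N)^2\qquad(z\in N).
\end{equation}
Indeed, modulo $J(N)^2$ the sum equals $(zy-1)^m$. As a function of $z$ it is a homomorphism vanishing on more than half of $N$.

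\begin{lemma}\label{growth} If $A$ has type $m$, then $g(l)=\dim A/\m^l$ grows subexponentially. In particular, this holds for $\Omega$.
\end{lemma}
\begin{proof} We use induction on $m$, the case $m=0$ being trivial. Choose nontrivial elements $z_i$, with normal closures $N_i$, such that $z_{i+1}\in[N_i,S]$. Then $z_i-1\in\m^i$. By Lemma \ref{density} there are $i_0$ and a conjugation-invariant set $Y_0\subseteq Y$ of positive measure such that \eqref{deriv} holds for $y\in Y_0$ and $N=N_i$ whenever $i\geq i_0$. The right ideal $\mathfrak a$ generated by the $(y-1)^{m-1}$ with $y\in Y_0$ is two-sided, and $A/\mathfrak a$ has type $m-1$. So the numbers $f_j=\dim(\m^j+\mathfrak a)/(\m^{j+1}+\mathfrak a)$ grow subexponentially. For each $j$ choose $f_j$ elements $u\in\m^j$ spanning this factor.

Let $J=J(N_i)$ with $i\geq i_0$. By \eqref{deriv}, $(z_i-1)\mathfrak a\subseteq\m J$. Thus the elements $(z_i-1)u$ generate $J$ as a left ideal. With $g(l)=0$ for $l\leq0$, it follows that
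$$g(l)\leq\dim A/J+\sum_jf_j\,g(l-i-j).$$
Given $0<\tau<1$, choose $i$ with $\tau^i\sum f_j\tau^j<1$. The inequality then bounds the partial sums of $\sum g(l)\tau^l$, so this series converges.
\end{proof}

Now fix an infinite quotient $A$ of $\Omega$ whose type $m$ is as small as possible. Then $m\geq2$. Let $Y^*$ consist of those $y\in Y$ such that, for each open normal subgroup $P$, the density of $Y$ in $\gamma_i(P)y$ tends to $1$. This is a conjugation-invariant set of positive measure. By minimality of $m$, the elements $(y-1)^{m-1}$ with $y\in Y^*$ generate an open ideal of $\Omega$.

Write $\sigma_r(y)=1+y+\dots+y^{r-1}$, and let $q'$ be the largest power of $p$ not exceeding $m$. Let $\mathfrak b$ be the ideal of $\Z_p[[S]]$ generated by the $\sigma_{q'}(y)$ with $y\in Y^*$. Since $\sigma_{q'}(y)\equiv(y-1)^{q'-1}$ modulo $p$, the quotient by $\mathfrak b$ is finitely generated over $\Z_p$. As $S$ is a counterexample, it acts on this quotient through a finite group. So $P-1\subseteq\mathfrak b$ for some open normal subgroup $P$, and $\mathfrak b$ is finitely generated as a right ideal. We can therefore choose $y_1,\dots,y_h\in Y^*$ such that
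\begin{itemize}
\item the elements $\sigma_{q'}(y_l)$ generate $\mathfrak b$ as a right ideal;
\item the elements $(y_l-1)^{m-1}$ generate an open left ideal and an open right ideal of $A$.
\end{itemize}
Put $\gamma_i=\gamma_i(P)$, $J_i=J(\gamma_i)\subseteq A$ and $\delta(i)=\dim A/J_i$. In the next three lemmas $i$ is so large that $Y$ has density greater than $1-2^{-m}$ in each coset $\gamma_iy_l$.

\begin{lemma}\label{dedekind} With $k=mh$ we have $J_{i+1}^k\subseteq J_{2i}$.
\end{lemma}
\begin{proof} We imitate Dedekind's proof of the independence of characters. Put $N=\gamma_i$ and work modulo $J(N')\subseteq J_{2i}$. Regard $N/N'$ as a left $\Z_p[[S]]$-module, and let $y$ be one of the $y_l$. Then $(zy)^j=\chi_j(z)y^j$ for $z\in N$, where $\chi_j$ is the endomorphism $\sigma_j(y)$ of $N/N'$. So $\phi(z)=(zy-1)^m$ is a linear combination of the $\chi_j(z)y^j$, $0\leq j\leq m$, with last coefficient $1$.

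Take $z_0,\dots,z_{m-1}\in N$ and apply in succession the operations $\phi(z)\mapsto\phi(zz_j)-\chi_j(z_j)\phi(z)$. The result is
$$\prod_{j<m}\bigl(\chi_m(z_j)-\chi_j(z_j)\bigr)\,\chi_m(z)y^m.$$
It is also a combination of $2^m$ translates of $\phi$, and these vanish simultaneously for some $z$. Hence the product over $j<m$ is zero.

In additive notation $\chi_m-\chi_j=y^j\sigma_{m-j}(y)$. If $p^e$ is the $p$-part of $m-j$, this is a unit multiple of $\sigma_{p^e}(y)$, which divides $\sigma_{q'}(y)$. Therefore a product of any $m$ elements $w-1$ with $w\in\sigma_{q'}(y)(N/N')$ is zero. The $h$ subgroups $\sigma_{q'}(y_l)(N/N')$ generate $\mathfrak b(N/N')$, which contains $\gamma_{i+1}/N'$. The lemma follows by commutativity.
\end{proof}

Let $E$ be the quotient of the $A$-bimodule $A\,\widehat\otimes\,A$ by the closed subbimodule generated by the elements
$$\sum_{a+b=m-1}(y-1)^a\otimes y(y-1)^b,$$
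where $y$ runs over the conjugates of $y_1,\dots,y_h$. By the choice of the $y_l$, both $E/\m E$ and $E/E\m$ are finite. So for some $s$ the bimodule $E$ is generated by $s$ elements as a left module and by $s$ elements as a right module.

For $g\in S$ the map $a\otimes b\mapsto ag^{-1}\otimes gb$ preserves the defining subbimodule. In this way $\Omega$ acts on $E$ by bimodule endomorphisms. By \eqref{deriv}, each $z\in\gamma_i$ gives a bimodule map $\pi_z:E\to J_i/J_i^2$ sending $1\otimes1$ to $z-1$. It sends $g(1\otimes1)$ to $z^g-1$.

\begin{lemma}\label{small} $\log\delta(i)=o(i)$.
\end{lemma}
\begin{proof} Let $d(i)$ be the rank of $\gamma_i/\gamma_{i+1}$, so that $\gamma_i$ is normally generated in $P$ by $d(i)$ elements. The abelian group $\gamma_i/\gamma_{2i}$ has rank at most $d(i)\dim\Omega/J(P)^i$. This also bounds $d(j)$ for $i\leq j<2i$. Since $J(P)$ contains a power of $\m$, Lemma \ref{growth} gives $\log d(i)=o(i)$.

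The bimodule $J_i/J_i^2$ is a sum of $d(i)$ images of $E$. So $J_i^r$ is generated as a left ideal by $(sd(i))^r$ elements. Now Lemma \ref{dedekind} shows that $\delta(2i)\leq k(sd(i+1))^k\delta(i+1)$, and the result follows.
\end{proof}

\begin{lemma}\label{capelli} There is $j\geq1$, independent of $i$, such that $J_{i+j}^K\subseteq J_i^{K+1}$ whenever $2^K>\delta(i)$.
\end{lemma}
\begin{proof} Put $r=2s^3$. By a \emph{Capelli element} we mean an element
$$c=\sum_{\alpha\in S_r}\operatorname{sgn}(\alpha)\,\mu_0\lambda_{\alpha(1)}\mu_1\cdots\lambda_{\alpha(r)}\mu_r\qquad(\lambda_l,\mu_l\in\Omega).$$
The closed span of these elements is an ideal. If it were not open, $\Omega$ would have a just infinite quotient $B$ satisfying a polynomial identity. This algebra is prime, so its maximal ideal contains a nonzero central element $t$ by Rowen's theorem \cite{row}. Then $B/tB$ is finite and $B$ is free of finite rank over $\F_p[[t]]$, contrary to the choice of $S$. So the ideal contains some $\m^j$.

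Let $V$ be a finite left $A$-module. We claim that $c\otimes1$ has rank at most $\frac12\dim V$ on $E\otimes_AV$. Let $U$ be the set of $(v_1,\dots,v_r)\in V^r$ such that
$$\sum_l\lambda_l(e)\otimes v_l=0\quad\text{for all }e\in E.$$
Replacing $e$ by $ea$ shows that $U$ is a submodule. It suffices to test $s$ left generators $e$, and $\dim E\otimes_AV\leq s\dim V$. So $U$ has codimension at most $s^2\dim V$. If $V'$ is the sum of the coordinate projections of $U$, it follows that $r\dim V/V'\leq s^2\dim V$.

Fix $l$, and let $c_{l'}$ be the result of replacing $\lambda_l$ by $\lambda_{l'}$ in $c$. We can write $c_{l'}=\sum_\nu a_\nu\lambda_{l'}b_\nu$ with $a_\nu,b_\nu\in\Omega$ independent of $l'$. Hence $\sum_{l'}c_{l'}(e)\otimes v_{l'}=0$ for $(v_1,\dots,v_r)\in U$. But $c_{l'}=0$ for $l'\neq l$, so $c(e)\otimes v_l=0$. Thus $c\otimes1$ factors through $E\otimes_A(V/V')$, which has dimension at most $(s^3/r)\dim V$. This proves the claim.

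The image of $c\otimes1$ is again a left $A$-module, so we can iterate. For any Capelli elements $c_1,\dots,c_K$, the map $c_1\otimes\dots\otimes c_K\otimes1$ is zero on $E\otimes_A\dots\otimes_AE\otimes_AV$ as soon as $2^K>\dim V$. Taking $V=A/J_i$, we obtain
$$\pi_{z_1}(c_1E)\cdots\pi_{z_K}(c_KE)=0\quad\text{in }J_i^K/J_i^{K+1}$$
for all $z_1,\dots,z_K\in\gamma_i$. The image of $J_{i+j}$ in the finite bimodule $J_i/J_i^2$ lies in $\sum_z\pi_z(\m^jE)$, where $\m^j\subseteq\Omega$ acts by endomorphisms. It therefore lies in the sum of the subbimodules $\pi_z(cE)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{torsion}] For an open ideal $J\subseteq\m$ of $A$, let $o(J)$ be the largest $l$ with $J\subseteq\m^l$. The sequence $o(J^r)$ is superadditive. Since $A$ is infinite, $o(J^r)\leq ar$ when $\m^a\subseteq J$. So $\nu(J)=\lim o(J^r)/r$ is finite and positive. The function $\nu$ reverses inclusions, and $\nu(J^r)=r\nu(J)$.

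Put $K=\lfloor\log_2\delta(2i)\rfloor+1$. For large $i$, Lemmas \ref{dedekind} and \ref{capelli} give
$$k\geq\frac{\nu(J_{2i})}{\nu(J_{i+1})}\geq\Bigl(1+\frac1K\Bigr)^{\lfloor(i-1)/j\rfloor}.$$
By Lemma \ref{small} the right-hand side tends to infinity with $i$, a contradiction.
\end{proof}

\section{Engel pairs in finitely generated groups}

In this section $G$ is a finitely generated profinite group with an open normal pro-$p$ subgroup $P$. We will show that $G$ is virtually nilpotent if $\Pr(G)>0$ (Proposition \ref{fg}).

\begin{lemma}\label{vn} If $G$ is virtually nilpotent, then it has an open normal finite-by-nilpotent subgroup $C$ containing $y$ for almost every Engel pair $(x,y)$.
\end{lemma}
\begin{proof} Let $A$ be an open normal torsion-free nilpotent pro-$p$ subgroup. Let $C$ be the intersection of the centralizers of its upper central factors. Then $A$ lies in a finite term of the upper central series of $C$, so $C$ is finite-by-nilpotent by Baer's theorem.

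Each upper central factor $L$ of $A$ is torsion-free. By Fubini's theorem, the Engel pairs with $LD_1+LD_2\neq0$ form a null set. For the other pairs, $y$ is unipotent on $L\otimes\mathbb Q_p$ by Lemma \ref{axis}. It also acts with finite order, so it acts trivially.
\end{proof}

Note that $C$ has only finitely many elements of finite order, and that its pro-$p$ subgroups are nilpotent.

\begin{lemma}\label{linear} Let $G$ be a compact linear group over $\mathbb Q_p$ or $\F_p((t))$. Suppose that, for some $q\geq1$, the Engel pairs with $y^q$ unipotent have positive measure. Then $G$ is virtually unipotent.
\end{lemma}
\begin{proof} Let $\mathbf G$ be the Zariski closure of $G$. As in \cite{ls1}, a subvariety of $\mathbf G^2$ meeting $G^2$ in positive measure contains a connected component. To see this, take in it an irreducible subvariety of least dimension with the same property. Its distinct $G^2$-translates meet in null sets. So there are finitely many of them, and the subvariety is invariant under the identity component.

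Thus our two conditions hold identically on some $x\mathbf G^0\times y\mathbf G^0$. We can choose $x$ and $y$ to normalize a maximal torus $T$. Then $D_1$ and $D_2$ vanish on the cocharacter lattice of $T$, where $y$ acts with finite order. By Lemma \ref{axis}, $y$ centralizes $T$. Now $y^qu^q$ is unipotent for every $u\in T$, so $T=1$ and $\mathbf G^0$ is unipotent.
\end{proof}

\begin{lemma}\label{support} Let $\Lambda$ be an infinite quotient of $\F_p[[G]]$ in which a nonzero element of $\F_p\mathcal F$ vanishes on a subset of $G^2$ of positive measure. Then $\Lambda$ has an infinite finitely generated right module $M$ with the following property. For each $z\in P$ there is $s$ such that, for all large $e$, either $z^{p^e}$ acts trivially on $M$, or $\dim V(z^{p^e}-1)>\frac1s\dim V$ for some finite quotient $V$ of $M$.
\end{lemma}
\begin{proof} Let $\m$ be the ideal generated by $P-1$. View $\mathcal F$ as a tree, with an edge labelled $i$ from $\nu$ to $\xi_i\nu$. Let $T$ be a finite subtree and let $X\subseteq G^2$ have positive measure. A \emph{$(T,X)$-relation} in a $\Lambda$-module is a tuple $(u_\nu)_{\nu\in T}$ such that
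$$\sum_{\nu\in T}u_\nu\,g\,\nu(x)=0\qquad(g\in P,\ x\in X).$$
Let $M(T,X)$ be the universal profinite module generated by such a tuple. It is zero if $|T|=1$, and by hypothesis it is infinite for some $T$ and $X$. Choose these with $|T|$ minimal. We may assume that $1\in T$ and that $X$ lies in one coset of $P\times P$. Let $M$ be a just infinite quotient of $M(T,X)$.

Given $z$, let $N_e$ be the normal closure of $z^{p^e}$ in $G$. By Lemma \ref{density} there are $e_0$ and a set $X'\subseteq X$ of positive measure such that $X$ has density greater than $1/2$ in $x(N_e\times N_e)$ for $x\in X'$ and $e\geq e_0$. Let $T'$ be obtained from $T$ by removing a leaf. Then $M(T',X')$ is finite, so it is annihilated by some $\m^c$.

Fix $e\geq e_0$ and a finite quotient $V$ of $M$. Put $V_l=V\m^l$, and let $J$ be the ideal generated by $N_e-1$. We claim that $\m^c$ annihilates each module $Q=V_lJ/V_{l+1}J$.

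Multiply the generating tuple of $V$ by a product of $l$ elements of $P-1$. This gives another $(T,X)$-relation $(u_\nu)$, and the entries of all such relations generate $V_l$. For $x\in X'$ and an edge $a$ of $T$, let $w_a$ be the sum of $u_\nu\nu(x)$ over the vertices $\nu$ separated from $1$ by $a$. The value of $\sum u_\nu\nu(x_1h_1,x_2h_2)$ in $Q$ is a homomorphism in $(h_1,h_2)\in N_e\times N_e$. It vanishes on more than half of this group, and hence everywhere. Explicitly, for $i=1,2$ and $h\in N_e$,
$$\sum_{a\text{ labelled }i}\pm\,w_a\nu_a(x)^{-1}(h-1)\,\nu_a(x)=0\quad\text{in }Q,$$
where $\nu_a$ is the initial vertex of $a$. Conjugating $h$ by $x_i$ gives the same formula with terminal vertices. For each $i$, one of these choices has all the $\nu_a$ in $T'$, and we use that choice.

Modulo $V_{l+1}$, the vector $w_a'=w_a\nu_a(x)^{-1}$ does not depend on $x$. Also $w_a'(h-1)g=w_a'(h^g-1)$ in $Q$ for $g\in P$. Thus the elements $\pm w_a'(h-1)$, completed by zeros, form a $(T',X')$-relation in $Q$, and so they are annihilated by $\m^c$. The vectors $w\in V_l$ with $w(N_e-1)\m^c=0$ in $Q$ form a submodule, which therefore contains all the $w_a$. Each $u_\nu\nu(x)$ is a linear comb<br>ination of the $w_a$ (for $\nu=1$ use the relation itself). The claim follows.

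Let $B$ be a basis of $\Lambda$ modulo $\m^c$. The claim gives $V_lJ=V_l(z^{p^e}-1)B+V_{l+1}J$ for all $l$, whence $\dim VJ\leq|B|\dim V(z^{p^e}-1)$. If $z^{p^e}$ acts nontrivially on the just infinite module $M$, then $\dim V/VJ$ has a bound independent of $V$. So $s=2|B|$ has the required property.
\end{proof}

\begin{proposition}\label{fg} If $\Pr(G)>0$, then $G$ is virtually nilpotent.
\end{proposition}
\begin{proof} Let $P_i$ be the dimension subgroups of $P$ in characteristic $p$. By Lemma \ref{density} there are $i_0$ and a set $X$ of Engel pairs, of positive measure, such that for $i\geq i_0$ Engel pairs have density greater than $1/2$ in each coset of $P_i\times P_i$ meeting $X$. Then the values of $D_1$ and $D_2$ on $X$ annihilate $P_i/\Phi(P_i)$ for $i\geq i_0$. Let $\Lambda$ be the quotient of $\F_p[[G]]$ by the ideal generated by these values.

Suppose that $\Lambda$ is infinite, and take $M$ as in Lemma \ref{support}. Let $(x,y)\in X$ and $z=y^{|G:P|}$. By Lemma \ref{axis}, $y$ is unipotent on every finite quotient $V$ of $M$, and $\dim V(z^{p^e}-1)/\dim V$ tends to zero uniformly in $V$ as $e\to\infty$. So $y$ acts on $M$ as an element of finite $p$-power order. It follows that, for some power $q$ of $p$, the Engel pairs with $y^q=1$ have positive measure in the infinite group $\bar G=G/C_G(M)$.

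For a suitable such $y$, Proposition \ref{torsion} applies to the open pro-$p$ subgroup $\langle y\rangle\bar P$. Inducing the resulting representation, we obtain an infinite linear image of $\bar G$. This image is virtually nilpotent by Lemma \ref{linear}. By Lemma \ref{vn} it contains a finite set of positive measure, a contradiction.

Hence $\Lambda$ is finite. Then there is $c$ such that $\gamma_{i+c}(P)\leq\Phi(P_i)\leq P_{2i}$ for all $i\geq i_0$. Take $i$ large and $j$ prime to $p$ with $i+c\leq j<2i$. Lazard's formula gives $P_j=\gamma_j(P)P_{j+1}=P_{j+1}$, so $P$ has finite rank \cite[Theorems 11.2 and 11.4]{ddms}.

Let $U$ be an open normal uniform subgroup of $G$, with Lie lattice $L$. The $G$-modules $U^{p^i}/U^{p^{2i}}$ and $L/p^iL$ are isomorphic. By Lemma \ref{density}, $D_1$ and $D_2$ vanish on $L$ for almost every Engel pair, and then $y$ is unipotent on $L$. By Lemma \ref{linear}, the image of $G$ in $GL(L)$ is virtually unipotent. Since the kernel centralizes $U$, the group $G$ is virtually nilpotent.
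\end{proof}

\section{Proof of Theorem \ref{main}}

A probabilistic identity does not obviously pass to subgroups. The next lemma provides a substitute for this, and the one after it will give uniform bounds.

Let $G$ be a finite group with a normal $p$-subgroup $P$ of index at most $K$. Given $a_1,\dots,a_d\in G$ and $z_1,\dots,z_k\in P$, let $\Gamma$ be the free group on $\xi_1,\dots,\xi_d,\zeta_1,\dots,\zeta_k$. Let $\Delta$ be the kernel of the map $\Gamma\to G/P$ with $\xi_i\mapsto a_iP$ and $\zeta_j\mapsto1$. Denote by $\widehat\Gamma$ and $\widehat\Delta$ the completions for the pro-$p$ topology of $\Delta$. Call a homomorphism $\varphi:\widehat\Gamma\to G$ \emph{admissible} if $\varphi(\xi_i)\in a_iP$ and $\varphi(\zeta_j)=z_j$. For $u\in\widehat\Delta^d$ write $\xi u=(\xi_1u_1,\dots,\xi_du_d)$.

\begin{lemma}\label{reduce} There is $\theta=\theta(d,k,K)>0$, independent of $p$, with the following property. If $\Sigma$ has density $\delta$ in $a_1P\times\dots\times a_dP$, then for some admissible $\varphi$ the set $\{u\in\widehat\Delta^d:\varphi(\xi u)\in\Sigma\}$ has measure at least $\theta\delta$.
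\end{lemma}
\begin{proof} Let $\alpha_u$ be the endomorphism of $\widehat\Gamma$ sending $\xi$ to $\xi u$ and fixing the $\zeta_j$. It is an automorphism if it is invertible on $\widehat\Delta/\Phi(\widehat\Delta)$. The dimension $r$ of this space is bounded in terms of $d,k,K$. The matrix of $\alpha_u$ is an affine function of $u$ modulo $\Phi(\widehat\Delta)$, and it is the identity when $u=1$. So its determinant is nonzero with probability at least $\max(1-r/p,\,p^{-dr})$. This has a positive lower bound $\theta(d,k,K)$.

When $\alpha_u$ is an automorphism, composition with it permutes the admissible maps. Then $\varphi(\xi u)\in\Sigma$ for a proportion $\delta$ of them. Now average over $u$.
\end{proof}

\begin{lemma}\label{select} Let $X_1,X_2,\dots$ be sets of measure at least $\delta>0$ in a countably based profinite group. There is a set $U$, whose closure has positive measure, such that each finite subset of $U$ lies in $X_t$ for infinitely many $t$.
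\end{lemma}
\begin{proof} Let $N_1\geq N_2\geq\cdots$ be a base of open normal subgroups. We choose finite sets $U_j$ and a decreasing sequence of infinite sets $I_j$ of indices, starting with $I_0=\mathbb N$. Take one random point in each coset of $N_j$. For each $t$, with probability at least $\delta/2$, a proportion at least $\delta/2$ of these points lies in $X_t$. By Fatou's lemma, some choice of points has this property for infinitely many $t\in I_{j-1}$. So some subset $U_j$, meeting a proportion at least $\delta/2$ of the cosets, lies in $X_t$ for all $t$ in an infinite set $I_j\subseteq I_{j-1}$. Put $U=\bigcup U_j$.
\end{proof}

In the next two lemmas $G$ and $P$ are as above and $\Pr(G)\geq\eps$. We fix cosets $aP$ and $bP$ such that Engel pairs have density at least $\eps$ in $aP\times bP$.

\begin{lemma}\label{smallp} There is $c=c(n,\eps,K,p)$ such that $P$ has a $c$-Engel subgroup of index at most $c$.
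\end{lemma}
\begin{proof} Let $Y$ be the set of $y\in bP$ which form an Engel pair with a proportion at least $\eps/2$ of the $x\in aP$. It has density at least $\eps/2$. Let $Z$ be the set of $z\in P$ for which $Y\cap Yz^{-1}$ has density at least $\eps^2/8$ in $bP$. By averaging, $Z$ has density at least $\eps^2/8$ in $P$. It is symmetric and contains $1$. So $\langle Z\rangle$ has bounded index, and any two of its elements lie in $\langle z_1,\dots,z_k\rangle$ for some $z_j\in Z$, where $k$ depends only on $\eps$. It suffices to bound the nilpotency class of such a subgroup.

Consider the system
\begin{equation}\label{system}
[x_j,{}_n\,y_j]=[x_j',{}_n\,y_jz_j]=1\qquad(1\leq j\leq k)
\end{equation}
in the $d=3k$ unknowns $x_j,x_j'\in aP$ and $y_j\in bP$. Its solutions have density at least $(\eps^4/32)^k$.

Suppose we have a sequence of examples $G_t$ in which the class of $\langle z_1,\dots,z_k\rangle$ tends to infinity. We may assume that they all have the same $\Delta$. For $u\in\widehat\Delta^d$, let $R(u)\subseteq\widehat\Delta$ be the set of commutators in \eqref{system}, evaluated at $\xi u$ and the $\zeta_j$. By Lemmas \ref{reduce} and \ref{select} there are admissible maps $\varphi_t:\widehat\Gamma\to G_t$ and a set $U\subseteq\widehat\Delta^d$ with closure of positive measure, such that any finitely many of the sets $R(u)$, $u\in U$, are killed by infinitely many $\varphi_t$.

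Let $N$ be the closed normal subgroup of $\widehat\Gamma$ generated by these sets, and put $H=\widehat\Gamma/N$. In $H$, the system \eqref{system} with $\zeta_j$ in place of $z_j$ has a solution set of positive measure. By Proposition \ref{fg}, $H$ is virtually nilpotent. For almost every solution, both $y_j$ and $y_j\zeta_j$ lie in the subgroup $C$ of Lemma \ref{vn}. So the $\zeta_j$ generate a pro-$p$ subgroup of $C$, which is nilpotent.

The pro-$p$ group $\widehat\Delta/N$ has finite rank and is therefore finitely presented. Hence finitely many of the sets $R(u)$ generate $N$ as a normal subgroup. So infinitely many $\varphi_t$ factor through $H$, contrary to the choice of the $G_t$.
\end{proof}

\begin{lemma}\label{largep} There are $p_0$ and $c$, depending only on $n,\eps,K$, such that $P$ is $c$-Engel if $p>p_0$.
\end{lemma}
\begin{proof} Take $z_1,z_2\in P$ and use the above notation with $d=k=2$ and $(a_1,a_2)=(a,b)$. There are boundedly many possibilities for $\Delta$. Let $R\leq\Delta$ be the normal closure in $\Gamma$ of all $[\xi_1u,{}_n\,\xi_2v]$ with $u,v\in\Delta$.

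Apply Proposition \ref{fg} to the completion of $\Gamma/R$ for the pro-$2$ topology of $\Delta/R$. It shows that the pro-$2$ completion of $\Delta/R$ has an open nilpotent subgroup, of class $c$ say. The torsion-free nilpotent quotients of $\Delta/R$ are residually $2$-groups, so they have class at most $c$. Thus $\gamma_{c+1}(\Delta/R)/\gamma_{c+2}(\Delta/R)$ is finite. We take $p_0$ larger than its order, so that each finite $p$-quotient of $\Delta/R$ has class at most $c$.

By Lemma \ref{reduce} there is an admissible $\varphi$ such that Engel pairs have density at least $\theta\eps$ in $xP_0\times yP_0$, where $x=\varphi(\xi_1)$, $y=\varphi(\xi_2)$ and $P_0=\varphi(\widehat\Delta)$. Since $z_1,z_2\in P_0$, it suffices to show that $P_0$ has class at most $c$. For this we may work in $\langle x,y,P_0\rangle$ modulo $\gamma_{c+2}(P_0)$. Let $W$ be generated by the values of the Engel word on $xP_0\times yP_0$. It is a normal subgroup of $P_0$. If $W=1$, then $P_0$ is a quotient of $\Delta/R$ and we are done.

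Otherwise choose $W_0\trianglelefteq P_0$ of index $p$ in $W$, and adjust $x$ and $y$ in their cosets so that $[x,{}_n\,y]\notin W_0$. Assume $p>c+1$. For $u,v\in P_0$, the Baker--Campbell--Hausdorff formula shows that
$$\lambda\mapsto[xu^\lambda,{}_n\,yv^\lambda]\,W_0\in W/W_0\cong\F_p$$
is a polynomial of degree at most $c+1$. It is nonzero at $0$. For $1\leq\lambda<p$ the map $(u,v)\mapsto(u^\lambda,v^\lambda)$ is a bijection, so averaging gives $\theta\eps\leq(c+1)/(p-1)$. This is impossible when $p_0$ is large enough.
\end{proof}

We can now complete the proof of the main result.

\begin{proof}[Proof of Theorem \ref{main}] Assume first that $g=1$ and $G$ is finite. By Proposition \ref{fitting}, $F(G)$ has bounded index. For each prime $p$, apply Lemma \ref{smallp} or Lemma \ref{largep} to $G/O_{p'}(F(G))$. For $p>p_0$ the group $O_p(G)$ satisfies an Engel identity of bounded length. For $p\leq p_0$ so does a subgroup of bounded index in $O_p(G)$. The normal core in $G$ of the direct product of these subgroups is as required.

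Next let $g=1$ and let $G$ be a compact Lie group. By analyticity, the Engel identity holds throughout a proportion at least $\eps$ of the components of $G^2$. In such a component choose $(x,y)$ normalizing a maximal torus $T$. As in Lemma \ref{linear}, $y$ centralizes $T$. The same is true of each element of $yN_{G^0}(T)$, so the Weyl group is trivial and $G^0=T$. Write $G=BT$ with $B$ a finite subgroup. The finite groups $G_k=B\{u\in T:u^{k!}=1\}$ satisfy $\Pr(G_k)\geq\eps$. So they have normal $m$-Engel subgroups $N_k$ of index at most $m$, with $m$ bounded. For infinitely many $k$ the product $N_kT$ is one and the same subgroup $N$. These $N_k$ become arbitrarily dense in $N$, so $N$ is $m$-Engel.

An arbitrary compact group is an inverse limit of Lie groups, each of which has only finitely many open subgroups. The case $g=1$ now follows by compactness.

Finally, let $g$ be arbitrary. Conjugate elements have fibres of equal measure, so $g$ has at most $1/\eps$ conjugates. They generate a closed normal subgroup $L$ whose centralizer has bounded index. As $\Pr(G/L)\geq\eps$, there is an open normal $m$-Engel subgroup $N/L$ of index at most $m$, with $m$ bounded. Then $C_N(L)$ is an open normal $(m+1)$-Engel subgroup of bounded index in $G$.
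\end{proof}

Recall that a word is a probabilistic identity of a residually finite group if it holds with positive probability in the profinite completion.

\begin{corollary}\label{cor}\hfill
\begin{enumerate}
\item A residually finite group with a probabilistic Engel identity is virtually $m$-Engel for some $m$, and so satisfies an identity. If it is finitely generated, it is virtually nilpotent.
\item If a profinite group involves $C_p\wr C_{p^k}$ for all $k$, then every fibre of every Engel word has measure zero.
\item If the almost right Engel elements, or the almost left Engel elements, of a profinite group do not form a null set, then the group has an open locally nilpotent subgroup which is $m$-Engel for some $m$.
\end{enumerate}
\end{corollary}
\begin{proof} Profinite Engel groups are locally nilpotent \cite{wz}, so (1) is immediate from Theorem \ref{main}. Statement (2) holds because, for fixed $m$ and large $k$, the group $C_p\wr C_{p^k}$ has no $m$-Engel subgroup of index at most $m$.

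For (3), let $g$ be almost right Engel. Choose an open normal subgroup $N$ containing no nontrivial element of the corresponding finite set. For every $x\in N$ we have $[g,{}_n\,x]=1$ when $n$ is large. The same argument applies to almost left Engel elements. By Fubini's theorem some Engel identity holds with positive probability, and Theorem \ref{main} applies.
\end{proof}

\end{document}
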